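\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\T}{\mathcal T}
\newcommand{\U}{\mathcal U}
\newcommand{\s}{\mathfrak S}
\newcommand{\bY}{\mathbf Y}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\asdim}{\operatorname{asdim}}
\newcommand{\stab}{\operatorname{Stab}}
\newcommand{\nest}{\sqsubseteq}
\newcommand{\propnest}{\sqsubset}
\newcommand{\trans}{\pitchfork}
\newcommand{\tsh}[2]{\{\!\{#1\}\!\}_{#2}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Property QT without residual finiteness}
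\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a virtually colorable relatively hierarchically hyperbolic group has property QT if the action on each of its domains is acylindrical or has property QT$_0$. This removes the separability and coboundedness hypotheses from a theorem of Tao. For quasi-median diagonal embeddings of colorable hierarchically hyperbolic groups, we obtain a necessary and sufficient condition.

We also show that every infinite hyperbolic group $G$, residually finite or not, acts on a product of $\dim\partial G+1$ quasi-trees with quasi-isometrically embedded orbits. This number of factors is optimal. It follows that all hyperbolic groups admit globally stable cylinders, which answers a question of Rips and Sela.
\end{abstract}

\maketitle

\section{Introduction}

A finitely generated group has \emph{property QT} if some isometric action of it on a finite $\ell^1$-product of quasi-trees has quasi-isometrically embedded orbits. It has \emph{property QT$_0$} if the action can be chosen diagonal, that is, induced by actions on the factors. More generally, an isometric action on a space $X$ has \emph{property QT$_0$} if there is an equivariant quasi-isometric embedding of $X$ in such a product with a diagonal action. We call such a map a \emph{QT$_0$ embedding}. Property QT is known for
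\begin{itemize}
\item mapping class groups and residually finite hyperbolic groups \cite{BBF21};
\item virtually colorable hierarchically hyperbolic groups (HHGs) in which every domain is a quasi-tree \cite{HP22};
\item residually finite groups that are hyperbolic relative to groups with property QT$_0$ \cite{HNY25}.
\end{itemize}
Tao \cite{Tao26} unified these results in a criterion for relative HHGs, and asked which HHGs have property QT.

Whenever a hyperbolic space other than a quasi-tree has to be dealt with, these proofs pass to a finite-index subgroup in which translates of certain quasi-axes have short overlaps. This is why separability is assumed. The assumption is a real restriction, since a hyperbolic group that is not residually finite has recently been constructed \cite{OAI26}. Petyt, Spriano and Zalloum \cite[\S1]{PSZ25} asked whether such groups have quasi-median QT embeddings.

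In this paper, we construct quasi-trees without passing to subgroups. For hyperbolic groups the result is sharp.

\begin{thm}\label{thm_hyp}
Every infinite hyperbolic group $G$ has a quasi-median QT$_0$ embedding in a product of $\dim\partial G+1$ quasi-trees. It has no quasi-isometric embedding in a product of fewer quasi-trees.
\end{thm}

Without equivariance, embeddings in products of $\dim\partial G+1$ trees are due to Buyalo--Lebedeva \cite{BL07} and Buyalo--Dranishnikov--Schroeder \cite{BDS07}. The following applications are proved in Section \ref{sec_apps}. Each was previously known under the assumption of residual finiteness \cite{PSZ25,HNY25,Tao26}. The first answers a question of Rips and Sela \cite{RS95}.

\begin{thm}\label{thm_apps}
\leavevmode
\begin{enumerate}
\item Every hyperbolic group admits globally stable cylinders.
\item A finitely generated relatively hyperbolic group has property QT$_0$ if and only if all its peripheral subgroups do.
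\item Admissible groups, hyperbolic-$2$-decomposable groups without distorted elements, and Artin groups of large and hyperbolic type have quasi-median QT embeddings.
\end{enumerate}
\end{thm}

Our main theorem uses the following terms. Background is given in Section \ref{sec_back}.

\begin{defn}
Let $(G,\s)$ be a relative HHG. A domain $U$ is \emph{acylindrical} if $\C U$ is hyperbolic and the image of $\stab_G(U)$ in $\operatorname{Isom}(\C U)$ acts acylindrically. As in \cite{Tao26}, $U$ is of \emph{type II} if the action $\stab_G(U)\curvearrowright\C U$ has property QT$_0$.
\end{defn}

\begin{thm}\label{thm_main}
Let $(G,\s)$ be a virtually colorable relative HHG in which every domain is acylindrical or of type II. Then $G$ has property QT. If $(G,\s)$ is colorable, then $G$ has property QT$_0$.

Moreover, if $(G,\s)$ is an HHG and the QT$_0$ embeddings of its non-acylindrical domains are quasi-median, then the embedding of $G$ is quasi-median.
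\end{thm}

In \cite[Theorem 1.5]{Tao26}, a domain that is not of type II has to be of \emph{type I}. This means that it is acylindrical and satisfies two further conditions: its stabilizer acts coboundedly on its nested region, and the elementary closures of its loxodromic elements are separable in $G$. Theorem \ref{thm_main} drops both. Neither of the two remaining hypotheses can be omitted (Proposition \ref{prop_sharp}), and the quasi-median statement has a converse.

\begin{thm}\label{thm_iff}
For a colorable HHG $(G,\s)$, the following are equivalent.
\begin{enumerate}
\item $G$ has a quasi-median QT$_0$ embedding.
\item For every domain $U$, the action $\stab_G(U)\curvearrowright\C U$ has a quasi-median QT$_0$ embedding.
\item The conclusion of \textup{(2)} holds for every domain that is not acylindrical.
\end{enumerate}
\end{thm}

The implication (1)$\Rightarrow$(2) extends \cite[Theorem 7.9]{PSZ25}, which treats the largest hyperbolic space of $G$. We do not characterize property QT for non-colorable HHGs, or for embeddings that are not quasi-median.

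\begin{proof}[Sketch of proof]
Given a family of long segments in a hyperbolic space, join two points by an edge if the geodesic between them follows no segment of the family. In Section \ref{sec_scattered} we show that this graph is a quasi-tree unless there is an ``escaping chain'' of nearly coincident segments. Long overlaps are allowed.

An escaping chain needs exponentially many segments, and an acylindrical orbit supplies only linearly many. So the orbit of any long segment gives a quasi-tree. In Section \ref{sec_acyl} we sort the thick segments of a domain into finitely many families without escaping chains. In Section \ref{sec_quasitrees} we assemble the quasi-trees of the different domains with projection complexes. In Section \ref{sec_optimal} we select segments more carefully, so that $\dim\partial G+1$ families suffice for a hyperbolic group.
\end{proof}

Several ingredients come from earlier work. Thick segments and the assembly of domains follow \cite{BBF21,HP22,Tao26}. The induction over scales in Lemma \ref{lem_scales} is modelled on the tree constructions in \cite{Buy05,BDS07}. Quasi-trees were obtained by enlarging generating sets in \cite{Bal17}. Section \ref{sec_optimal} uses a form of Krieger's marker lemma \cite{Kri82}, and is inspired by the long thin covers of \cite{BLR08}.

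\section{Background}\label{sec_back}

We write $f\preceq g$ if $f\le Ag+A$ for some constant $A$, and $f\asymp g$ if also $g\preceq f$. We set $\tsh{a}{K}=a$ if $a\ge K$, and $\tsh{a}{K}=0$ otherwise.

\subsection{Hyperbolic spaces and quasi-trees}

Let $(x|y)_p=\frac12(d(p,x)+d(p,y)-d(x,y))$. A geodesic space is \emph{$\delta$-hyperbolic} if $(x|z)_p\ge\min\{(x|y)_p,(y|z)_p\}-\delta$ for all $p,x,y,z$. We always take $\delta\ge1$. We use the standard consequences
\begin{gather}
(x_0|x_k)_p\ge\min_i\,(x_{i-1}|x_i)_p-\delta\lceil\log_2k\rceil,\label{eq_log}\\
(x|y)_p\le d(p,[x,y])\le (x|y)_p+2\delta.\label{eq_prod}
\end{gather}
An action of $H$ is \emph{acylindrical} if for each $\epsilon$ there are $R,N$ such that, whenever $d(u,v)\ge R$, at most $N$ elements of $H$ move both $u$ and $v$ by at most $\epsilon$.

The \emph{median} $\mu(x,y,z)$ is a point uniformly close to all three sides of a geodesic triangle on $x,y,z$. In a product it is taken coordinatewise. A map is \emph{quasi-median} if it preserves medians up to bounded error.

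By Manning's bottleneck criterion \cite[Theorem 4.6]{Man05}, a geodesic space is a quasi-tree if there is $\Delta$ such that any two points have a midpoint that lies within $\Delta$ of every path joining them. Conversely, in a quasi-tree every path from $x$ to $y$ passes uniformly close to every point of $[x,y]$.

\begin{lem}\label{lem_crit}
Let $X$ be a hyperbolic space, and let $Y$ be a graph with vertex set $X$ in which distinct points at distance at most $1$ are adjacent. Suppose that every point of every geodesic $[x,y]\subset X$ is within $Y$-distance $\Delta$ of every edge path from $x$ to $y$. Then $Y$ is a quasi-tree, and the identity $X\to Y$ is coarsely Lipschitz and quasi-median.
\end{lem}

\begin{proof}
Clearly $d_Y\le d+1$. Let $\gamma$ be a $Y$-geodesic from $x$ to $y$. Points along $[x,y]$ form an edge path from $x$ to $y$ in the $\Delta$-neighborhood of $\gamma$. This path passes within $2\Delta+1$ of each point of $\gamma$. Hence every path from $x$ to $y$ passes within $3\Delta+1$ of the midpoint of $\gamma$, and $Y$ is a quasi-tree. The median of a triple in $X$ is close to the three $X$-geodesics, and therefore to the three $Y$-geodesics.
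\end{proof}

\subsection{Projection axioms}

Let $\bY$ be a set of geodesic spaces, with nonempty subsets $\Pi_Y(X)\subset Y$ for $X\ne Y$. Put $d^\Pi_Y(X,Z)=\diam(\Pi_Y(X)\cup\Pi_Y(Z))$. This is a \emph{projection system} if, for some $\xi$ and all distinct $X,Y,Z$,
\begin{enumerate}
\item[(P0)] $\diam\Pi_Y(X)\le\xi$;
\item[(P1)] $d^\Pi_Y(X,Z)>\xi$ implies $d^\Pi_X(Y,Z)\le\xi$;
\item[(P2)] only finitely many $W$ have $d^\Pi_W(X,Z)>\xi$.
\end{enumerate}
For a point $x\in X$, set $\Pi_X(x)=x$, and $\Pi_Y(x)=\Pi_Y(X)$ if $Y\neq X$.

\begin{thm}[{\cite[\S4]{BBF15}, \cite[Theorems 4.1 and 6.3]{BBFS19}}]\label{thm_bbf}
Let $H$ act on a projection system of uniform quasi-trees. After moving the projections equivariantly by a bounded amount and increasing $\xi$, we may assume in addition that
\begin{enumerate}
\item[(P1$'$)] $d^\Pi_Y(X,Z)>\xi$ implies $\Pi_X(Y)=\Pi_X(Z)$.
\end{enumerate}
Then for every sufficiently large $K$ there is a quasi-tree $\C_K\bY\supset\bigsqcup_{Y\in\bY} Y$, to which the action of $H$ extends isometrically, such that $d_{\C_K\bY}(x,z)\asymp\sum_Y\tsh{d^\Pi_Y(x,z)}{K}$ for $x,z\in\bigsqcup Y$.
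\end{thm}

\subsection{(Relatively) hierarchically hyperbolic groups}

We refer to \cite{BHS19} and \cite[\S2.3]{Tao26} for the full definitions. A relative HHG $(G,\s)$ has a set $\s$ of \emph{domains}, on which $G$ acts with finitely many orbits. Two distinct domains are either nested ($V\propnest U$ denotes proper nesting), orthogonal ($\perp$) or transverse ($\trans$). The \emph{level} of $U$ is the largest size of a $\nest$-chain with top element $U$, and levels are bounded.

Each domain has a geodesic space $\C U$ and a projection $\pi_U\colon G\to\C U$. The spaces are uniformly hyperbolic, except possibly when $U$ is $\nest$-minimal. In an HHG there are no exceptions. If $V\propnest U$ or $V\trans U$, there is a subset $\rho^V_U\subset\C U$.

We use the usual convention that $g\in G$ induces isometries $\C U\to\C(gU)$, compatible with multiplication, for which $\pi$ and $\rho$ are equivariant \cite[\S2.1]{DHS20}. Since $G$ acts freely on itself, we may take $\pi_U$ single-valued. We abbreviate $d(\pi_Ux,\pi_Uy)$ to $d_U(x,y)$. There is a constant $E\ge1$ for which the following hold.
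\begin{enumerate}
\item[(H1)] The maps $\pi_U$ are $(E,E)$-coarsely Lipschitz with $E$-dense image, and $\diam\rho^V_U\le E$.
\item[(H2)] If $U\trans U'$, then $\min\{d_U(x,\rho^{U'}_U),d_{U'}(x,\rho^U_{U'})\}\le E$ for all $x$. If also $V\propnest U$ and $V\propnest U'$, then $d_U(\rho^V_U,\rho^{U'}_U)\le E$.
\item[(H3)] If $V\propnest U$ and $d_V(x,y)>E$, then every geodesic $[\pi_Ux,\pi_Uy]$ passes within $E$ of $\rho^V_U$.
\item[(H4)] For each sufficiently large $s$, we have $d_G(x,y)\asymp\sum_U\tsh{d_U(x,y)}{s}$ \cite[Theorem 6.10]{BHS19}.
\item[(H5)] Any two points are joined by a \emph{hierarchy path}: a uniform quasi-geodesic all of whose projections are uniform unparametrized quasi-geodesics \cite[Theorem 6.11]{BHS19}.
\item[(H6)] For $U\in\s$ and $x\in G$ there is $\mathfrak g_U(x)\in G$ whose projection to $\C V$ is within $E$ of $\pi_V(x)$ if $V\nest U$, of $\pi_V(1)$ if $V\perp U$, and of $\rho^U_V$ otherwise. This is a point of the standard product region \cite[\S5B]{BHS19}, \cite[\S2.3]{Tao26}.
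\end{enumerate}
An HHG has a coarse median $\mu$ for which the maps $\pi_U$ are uniformly quasi-median \cite[Theorem 7.3]{BHS19}.

We call $(G,\s)$ \emph{colorable} if each $G$-orbit of unbounded domains is pairwise transverse. It is \emph{virtually colorable} if this holds for the orbits of a finite-index subgroup.

\section{Quasi-trees from scattered families}\label{sec_scattered}

Let $X$ be a $\delta$-hyperbolic space and put $r=100\delta$. When a base point $p$ is fixed, we write $|x|=d(p,x)$.

A \emph{pair} is an element $(a,b)$ of $X\times X$, and its \emph{length} is $d(a,b)$. We say that $(x,y)$ \emph{$\epsilon$-crosses} $(a,b)$ if
\[d(x,a)+d(a,b)+d(b,y)\le d(x,y)+\epsilon.\]
If the endpoints of a subsegment of $[x,y]$, taken in order, $\epsilon$-cross $(a,b)$, then so does $(x,y)$. We say that $(a,b)$ \emph{points away from $p$} if $|a|+d(a,b)\le|b|+r$.

\begin{defn}
Let $D\ge r$. An \emph{escaping chain} is a sequence of pairs $(a_0,b_0),\dots,(a_k,b_k)$, all pointing away from some point $p$, such that, with $t=|b_0|$,
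\[t\le|b_i|\le t+2D,\qquad (b_{i-1}|b_i)_p\ge t-r,\qquad (b_0|b_k)_p<t-D.\]
A family $\A$ of pairs is \emph{$D$-scattered} if it is symmetric (closed under $(a,b)\mapsto(b,a)$), its members have length at least $10D$, and it contains no escaping chain.
\end{defn}

The first lemma will be used to rule out escaping chains.

\begin{lem}\label{lem_short}
A shortest escaping chain in a family has the following properties.
\begin{enumerate}
\item The points $b_i$ are distinct, and $k>2^{(D-r)/\delta-1}$.
\item $d(b_i,b_j)\le8D$ for all $i,j$.
\item If $u\in[a_i,b_i]$ and $u'\in[a_j,b_j]$ satisfy $d(u,b_i),d(u',b_j)\ge5D$, then
\[d(u,u')\le\big||b_i|-|b_j|\big|+\big|d(u,b_i)-d(u',b_j)\big|+3r.\]
\end{enumerate}
\end{lem}

\begin{proof}
A repetition among the $b_i$ would let us shorten the chain. The bound on $k$ follows from \eqref{eq_log}.

By minimality $(b_0|b_i)_p\ge t-D$ for $i<k$, so $(b_0|b_k)_p\ge t-D-\delta$. Thus $(b_i|b_j)_p\ge t-2D$ for all $i,j$, which gives (2).

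In (3), the pair $(u,b_i)$ points away from $p$. Hence
\[0\le|u|-|b_i|+d(u,b_i)\le r\qquad\text{and}\qquad (u|b_i)_p\ge|u|-r/2,\]
and likewise for $u'$. In particular $|u|\le t-2D\le(b_i|b_j)_p$. It follows that $(u|u')_p\ge\min\{|u|,|u'|\}-r/2-2\delta$. So $d(u,u')\le\big||u|-|u'|\big|+r+4\delta$, and (3) follows.
\end{proof}

The definition concerns one scale at a time. The next lemma handles all scales together.

\begin{lem}\label{lem_scales}
Let $\A$ be $D$-scattered, and let $(a_0,b_0),\dots,(a_k,b_k)\in\A$ point away from $p$. Suppose that $(b_{i-1}|b_i)_p\ge\min\{|b_{i-1}|,|b_i|\}-60\delta$ for all $i$. Then
\[(b_0|b_k)_p\ge\min_i|b_i|-D-2\delta.\]
\end{lem}

\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. Let $t=|b_h|$ be the minimum. Call $b_i$ \emph{low} if $|b_i|\le t+2D$, and \emph{high} otherwise. If $b_i,\dots,b_j$ are all high, the inductive hypothesis gives $(b_i|b_j)_p\ge t+D-2\delta\ge t$. So two successive low points have product at least $t-62\delta\ge t-r$.

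The low terms from $b_h$ onwards do not form an escaping chain. Hence the last low point $b$ satisfies $(b_h|b)_p\ge t-D$. All later points are high, so $(b|b_k)_p\ge t-61\delta$. Therefore $(b_h|b_k)_p\ge t-D-\delta$. By symmetry $(b_h|b_0)_p\ge t-D-\delta$, and the lemma follows.
\end{proof}

For a scattered family $\A$, let $Y(\A)$ be the graph with vertex set $X$ in which distinct points $x,y$ are adjacent if $(x,y)$ $r$-crosses no member of $\A$. Distinct points at distance at most $1$ are adjacent. If $x,y$ are adjacent, then so are any two distinct points of $[x,y]$. Every group of isometries that preserves $\A$ acts on $Y(\A)$.

\begin{prop}\label{prop_qt}
Let $\A$ be $D$-scattered and let $Y=Y(\A)$.
\begin{enumerate}
\item $Y$ is a quasi-tree, and the identity $X\to Y$ is coarsely Lipschitz and quasi-median.
\item Suppose that $[x,y]$ has $N$ subsegments with disjoint interiors, the endpoints of each of which $20\delta$-cross a member of $\A$. Then $d_Y(x,y)\ge N/3$.
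\end{enumerate}
\end{prop}

\begin{proof}
Let $x=x_0,\dots,x_m=y$ be an edge path in $Y$ with $m\ge1$, and let $p\in[x,y]$. We claim that
\begin{equation}\label{eq_bottle}
d_Y(p,q)\le1\quad\text{for some $i$ and some }q\in[x_{i-1},x_i].
\end{equation}
Suppose not, and let $q_i$ be a point of $[x_{i-1},x_i]$ nearest to $p$. Then $(p,q_i)$ $r$-crosses some $(a_i,b_i)\in\A$. This pair points away from $p$, and
\[|q_i|\ge(b_i|q_i)_p\ge|b_i|-r/2.\]
For $j\in\{i-1,i\}$, the triangle inequality and \eqref{eq_prod} give $(q_i|x_j)_p\ge(x_{i-1}|x_i)_p\ge|q_i|-2\delta$. Hence $(b_i|x_j)_p\ge|b_i|-53\delta$. Passing through $x_i$, we obtain
\[(b_i|b_{i+1})_p\ge\min\{|b_i|,|b_{i+1}|\}-54\delta.\]
Put $t=\min_i|b_i|\ge10D-r$. Lemma \ref{lem_scales} gives $(b_1|b_m)_p\ge t-D-2\delta$, and so $(x|y)_p\ge t-D-4\delta>0$. This contradicts $p\in[x,y]$ and proves \eqref{eq_bottle}. Now (1) follows from Lemma \ref{lem_crit} with $\Delta=2$.

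For (2), assume $N\ge1$. Choose $u_0,\dots,u_N$ in order on $[x,y]$ so that each $(u_{i-1},u_i)$ $20\delta$-crosses a member of $\A$. We first show that $d_Y(u_i,u_j)>3$ when $j\ge i+3$.

Otherwise there are points $u_i=y_0,y_1,y_2,y_3=u_j$, with consecutive ones equal or adjacent. By \eqref{eq_log} and \eqref{eq_prod}, each of $u_i,\dots,u_j$ lies within $4\delta$ of one of the three geodesics $[y_{l-1},y_l]$. Two of these points lie within $4\delta$ of the same geodesic. Its endpoints, in a suitable order, then $36\delta$-cross a member of $\A$. This is a contradiction.

Now apply \eqref{eq_bottle} to a $Y$-geodesic from $x$ to $y$ and to each $p=u_i$. Two points $u_i,u_j$ assigned to the same edge have $d_Y(u_i,u_j)\le3$. So each edge is used at most three times, and $N+1\le3d_Y(x,y)$.
\end{proof}

\section{Estimation of distances in acylindrical domains}\label{sec_acyl}

\subsection{Acylindrical actions}

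Let $H$ act acylindrically on a $\delta$-hyperbolic space $X$. We give $X\times X$ the maximum metric. By an \emph{orbit} of pairs we mean a set $H(a,b)\cup H(b,a)$.

\begin{lem}\label{lem_orbit}
There are $D\ge r$ and $L\ge20D$ such that the orbit of every pair of length at least $L$ is $D$-scattered.
\end{lem}

\begin{proof}
Let $R,N$ be the acylindricity constants for $\epsilon=4r$. Choose $D\ge r$ with
\[2^{(D-r)/\delta-1}\ge2N(2D/r+1),\]
and let $L=2R+20D$. Let $w$ be the midpoint of a geodesic $[a,b]$ of length at least $L$. Consider a shortest escaping chain in the orbit of $(a,b)$. Each term is $h_i(a,b)$ or $h_i(b,a)$ for some $h_i\in H$.

Divide the indices into at most $2(2D/r+1)$ classes, so that within a class the orientation is the same and the numbers $|b_i|$ differ by at most $r$. If $i,j$ are in one class, then Lemma \ref{lem_short}(3) shows that $h_j^{-1}h_i$ moves $w$, and a fixed one of $a,b$, by at most $4r$. The $h_i$ in a class are distinct because the $b_i$ are. So each class has at most $N$ elements. This contradicts the lower bound on $k$ in Lemma \ref{lem_short}(1).
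\end{proof}

\begin{prop}\label{prop_color}
Let $D,L$ be as in Lemma \ref{lem_orbit}. Let $\B$ be a symmetric $H$-invariant family of pairs with lengths in $[L,L+4\delta]$. Suppose that every ball of radius $8D$ in $\B$ is covered by $N$ sets of diameter at most $\delta$. Then there are $H$-invariant $D$-scattered families $\A_0,\dots,\A_N$ such that every member of $\B$ is within $\delta$ of a member of some $\A_i$.
\end{prop}

\begin{proof}
Choose a maximal set of orbits in $\B$ such that members of different orbits are more than $\delta$ apart. Every member of $\B$ is within $\delta$ of a member of a chosen orbit.

Call two chosen orbits \emph{neighbors} if they have members within $8D$ of each other. Each neighbor of an orbit meets the $8D$-ball about any fixed member of that orbit. So an orbit has at most $N$ neighbors, and we can color the chosen orbits with $N+1$ colors so that neighbors get different colors. Let $\A_i$ be the union of the orbits of color $i$.

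By Lemma \ref{lem_short}(2) and (3), any two terms of a shortest escaping chain in $\A_i$ are within $8D$ of each other. Such a chain would lie in a single orbit, contrary to Lemma \ref{lem_orbit}.
\end{proof}

\begin{rem}
Property QT$_0$ for hyperbolic groups already follows. In a Cayley graph there are finitely many orbits of pairs of vertices of length $\lceil L\rceil$. Apply Proposition \ref{prop_qt} to each of them.
\end{rem}

\subsection{Thick pairs in a domain}

Let $(G,\s)$ be a relative HHG. The next lemma takes the place of the coboundedness assumption of \cite{Tao26}.

\begin{lem}\label{lem_proper}
For each $T$ there is $N$ such that, for all $U\in\s$ and $x\in G$, the set
\[\{\pi_U(y): d_V(x,y)\le T\text{ for all }V\nest U\}\]
is covered by $N$ balls of radius $E$.
\end{lem}

\begin{proof}
For such $y$, all projections of $\mathfrak g_U(x)$ and $\mathfrak g_U(y)$ are within $T+3E$ of each other. By (H4), $\mathfrak g_U(y)$ lies in a ball of $G$ about $\mathfrak g_U(x)$ whose radius depends only on $T$. This ball is finite, and $\pi_U(y)$ is within $E$ of $\pi_U(\mathfrak g_U(y))$.
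\end{proof}

Write $n_U^s(x,y)$ for the number of domains $V\propnest U$ with $d_V(x,y)\ge s$.

\begin{prop}\label{prop_local}
Let $U$ be acylindrical or of type II, and let $s>0$. There are a constant $A$ and finitely many $\stab_G(U)$-equivariant coarsely Lipschitz maps $\phi_i\colon\C U\to Y_i$ to quasi-trees such that, for all $x,y\in G$,
\begin{equation}\label{eq_local}
d_U(x,y)\le A\Big(\sum_i d_{Y_i}(\phi_i\pi_Ux,\phi_i\pi_Uy)+n_U^s(x,y)+1\Big).
\end{equation}
If $U$ is acylindrical, the $\phi_i$ can be chosen quasi-median.
\end{prop}

\begin{proof}
For type II this is the definition, so assume that $U$ is acylindrical. Choose $\delta\ge10E$ so that $\C U$ is $\delta$-hyperbolic, and so that every geodesic $[\pi_Ux,\pi_Uy]$ lies in the $\delta$-neighborhood of the projection of any hierarchy path from $x$ to $y$. Let $D,L$ be given by Lemma \ref{lem_orbit} for the image of $\stab_G(U)$.

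By (H5), there is $T\ge E$ such that $d_V(x',y')\le T$ whenever $d_V(x,y)<s$ and $x',y'$ lie on a hierarchy path from $x$ to $y$. Let $\B$ be the family of \emph{thick} pairs
\[\B=\{(\pi_Ux,\pi_Uy): L\le d_U(x,y)\le L+4\delta,\ d_V(x,y)\le T\text{ for all }V\propnest U\}.\]

Suppose that $(x,y)$ and $(x',y')$ define members of $\B$ at distance at most $8D$, and let $V\propnest U$. Since $L>16D+3E$, the set $\rho^V_U$ is not within $E$ of both $[\pi_Ux,\pi_Ux']$ and $[\pi_Uy,\pi_Uy']$. By (H3), one of $d_V(x,x')$ and $d_V(y,y')$ is at most $E$. By thickness, both are at most $2T+E$. So Lemma \ref{lem_proper} shows that $\B$ satisfies the hypothesis of Proposition \ref{prop_color}. Let $\A_i$ be the resulting families, let $Y_i=Y(\A_i)$, and let $\phi_i$ be the identity.

Given $x,y$, place points $u_0,\dots,u_n$ along $[\pi_Ux,\pi_Uy]$ at intervals of $L+2\delta$, where $n=\lfloor d_U(x,y)/(L+2\delta)\rfloor$. Choose $x_j$ on a hierarchy path from $x$ to $y$ with $d(\pi_Ux_j,u_j)\le\delta$.

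Suppose that $(\pi_Ux_{j-1},\pi_Ux_j)\notin\B$. Then $d_V(x_{j-1},x_j)>T$ for some $V\propnest U$. This $V$ is counted by $n^s_U(x,y)$. By (H3), $\rho^V_U$ is within $5\delta$ of $[u_{j-1},u_j]$, so each $V$ arises for at most two values of $j$.

For every other $j$, the pair $(u_{j-1},u_j)$ is within $2\delta$ of a member of some $\A_i$, and therefore $8\delta$-crosses it. Proposition \ref{prop_qt} gives
\[n-2n_U^s(x,y)\le3\sum_id_{Y_i}(\pi_Ux,\pi_Uy).\qedhere\]
\end{proof}

\section{Construction of quasi-trees}\label{sec_quasitrees}

In the first two subsections, $(G,\s)$ is a relative HHG, and $H<G$ is a finite-index subgroup whose orbits of unbounded domains are pairwise transverse.

\subsection{Quasi-trees from an orbit of domains}

Let $\U$ be the $H$-orbit of an unbounded domain $U$. The first lemma is a variant of \cite[Lemma 3.1]{Tao26}.

\begin{lem}\label{lem_two}
For $x,y\in G$ and $V\in\s$, at most two domains $W\in\U$ satisfy $V\propnest W$ and $d_W(x,y)>7E$.
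\end{lem}

\begin{proof}
By (H2), all but at most one of the domains $W\in\U$ with $V\propnest W$ satisfy $d_W(x,\rho^V_W)\le3E$. The same holds for $y$. If both inequalities hold, then $d_W(x,y)\le7E$.
\end{proof}

Let $\phi\colon\C U\to Y$ be a $\stab_H(U)$-equivariant coarsely Lipschitz map to a quasi-tree. Translating by $H$ gives an equivariant collection of maps $\phi_W\colon\C W\to Y_W$, for $W\in\U$. Put $d^\phi_W(x,y)=d(\phi_W\pi_Wx,\phi_W\pi_Wy)$. The following construction is that of \cite[\S3]{HP22} and \cite[\S5.2]{Tao26}. We include a proof in the form we need.

\begin{prop}\label{prop_glue}
There are a constant $K$, a quasi-tree $\T$ with an $H$-action, and an $H$-equivariant coarsely Lipschitz map $\Phi\colon G\to\T$ such that
\[\sum_{W\in\U}\tsh{d^\phi_W(x,y)}{K}\preceq d_\T(\Phi x,\Phi y).\]
If $(G,\s)$ is an HHG and $\phi$ is quasi-median, then $\Phi$ can be chosen quasi-median.
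\end{prop}

\begin{proof}
Let $\bY=\{Y_W\}_{W\in\U}$, and use domains to name its members. Define $\Pi_W(V)=\phi_W(\rho^V_W)$. The point $x_V=\mathfrak g_V(1)$ projects within $E$ of $\rho^V_W$ for each $W\in\U-\{V\}$. Hence (P0), (P1) and (P2) follow from (H1), (H2) and (H4), applied to these points. Modify the projections as in Theorem \ref{thm_bbf}.

Write $G=\bigsqcup_iHg_i$ and set $\Phi(hg_i)=h\,\phi\pi_U(x_U)\in Y_{hU}$. The distance from $hg_i$ to $hx_U$ is uniformly bounded. So $\Pi_W(\Phi x)$ is uniformly close to $\phi_W\pi_W(x)$ for all $W$ and $x$, and there is $c_0$ with
\[\big|d^\Pi_W(\Phi x,\Phi y)-d^\phi_W(x,y)\big|\le c_0.\]
Let $\T=\C_{K_0}\bY$ for a large $K_0$, and let $K=K_0+2c_0$. The required inequality follows from Theorem \ref{thm_bbf}. The map $\Phi$ is coarsely Lipschitz because it is $H$-equivariant and $H$ has finitely many orbits of edges in the Cayley graph of $G$.

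Now suppose that $(G,\s)$ is an HHG and $\phi$ is quasi-median. Let $m=\mu(x,y,z)$, and let $\gamma$ be the concatenation of hierarchy paths from $x$ to $m$ and from $m$ to $y$. Every projection of $\gamma$ is a uniform unparametrized quasi-geodesic. So there is $c$, independent of $K_0$, such that whenever $u,w,v$ occur in this order on $\gamma$,
\begin{equation}\label{eq_mono}
d^\Pi_W(\Phi u,\Phi w)\le d^\Pi_W(\Phi u,\Phi v)+c\qquad\text{for all }W\in\U.
\end{equation}
Take $K_0>c+2\xi$. We claim that $d_\T(\Phi u,\Phi w)\preceq d_\T(\Phi u,\Phi v)$.

Let $W_u,W_w,W_v$ name the spaces that contain $\Phi u,\Phi w,\Phi v$. Let $\mathcal V$ be the set of all other $W$ with $d^\Pi_W(W_u,W_w)\ge K_0$, and let $V,V'\in\mathcal V$ be distinct. By (P1), after exchanging them we may assume that $d^\Pi_{V'}(V,W_u)\le\xi$. Then $d^\Pi_{V'}(V,W_w)>\xi$, and $d^\Pi_{V'}(V,W_v)>\xi$ by \eqref{eq_mono}. So (P1$'$) gives
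\[\Pi_V(W_w)=\Pi_V(V')=\Pi_V(W_v).\]
Thus $\Pi_V(W_w)=\Pi_V(W_v)$ for all but at most one $V\in\mathcal V$. With at most four exceptions, each term in the distance formula for $(\Phi u,\Phi w)$ is therefore bounded by the corresponding term for $(\Phi u,\Phi v)$. By \eqref{eq_mono}, each exceptional term exceeds its counterpart by at most $K_0+c$. This proves the claim.

Since $\T$ is a quasi-tree, the coarse path $\Phi\gamma$ passes uniformly close to $\mu(\Phi x,\Phi y,\Phi m)$ both before and after $\Phi m$. Say it does so at $\Phi u$ and $\Phi v$. By the claim, $\Phi m$ is uniformly close to $\Phi u$, and hence to $[\Phi x,\Phi y]$. The same holds for the other two sides of the triangle, so $\Phi$ is quasi-median.
\end{proof}

\subsection{Proof of Theorem \ref{thm_main}}

Let $\s_\ell$ be the set of domains of level at most $\ell$. We find, by induction on $\ell$, a threshold $s_\ell$ and finitely many maps $\Phi_k\colon G\to\T_k$ from Proposition \ref{prop_glue} such that
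\begin{equation}\label{eq_ind}
\sum_{U\in\s_\ell}\tsh{d_U(x,y)}{s_\ell}\preceq\sum_kd_{\T_k}(\Phi_kx,\Phi_ky).
\end{equation}
The set $\s_0$ is empty. Choose $s_0$ large enough for (H4), larger than $7E$, and larger than the diameters of all bounded domains.

For the inductive step, apply Proposition \ref{prop_local} with $s=s_{\ell-1}$ to representatives of the finitely many $H$-orbits of unbounded domains of level $\ell$. Then apply Proposition \ref{prop_glue} to each resulting map $\phi_i$. Let $A$ and $K$ be the largest constants that occur, and let $N$ bound the number of maps for one domain. Set $s_\ell=\max\{s_{\ell-1},2A(NK+1)\}$. If $U$ has level $\ell$ and $d_U(x,y)\ge s_\ell$, then \eqref{eq_local} gives
\[d_U(x,y)\le2A\Big(\sum_i\tsh{d^{\phi_i}_U(x,y)}{K}+n_U^{s_{\ell-1}}(x,y)\Big).\]
Sum over these $U$. Proposition \ref{prop_glue} controls the first terms on the right. By Lemma \ref{lem_two}, each domain of $\s_{\ell-1}$ is counted at most twice for each orbit in the sum of the second terms. So this sum is controlled by \eqref{eq_ind} for $\ell-1$. This proves \eqref{eq_ind} for $\ell$.

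For the largest $\ell$, \eqref{eq_ind} and (H4) show that $\Phi=(\Phi_k)$ is an $H$-equivariant quasi-isometric embedding of $G$. Under the additional hypotheses of the theorem, every $\Phi_k$ is quasi-median. If $(G,\s)$ is colorable, we take $H=G$ and are done. In general, write $G=\bigsqcup_jg_jH$. The map $x\mapsto(\Phi(g_j^{-1}x))_j$ is equivariant for the induced action of $G$, as in \cite[\S2.2]{BBF21}. It is a quasi-isometric embedding, and it is quasi-median if $\Phi$ is. \qed

\subsection{Proof of Theorem \ref{thm_iff}}

Clearly (2) implies (3), and (3) implies (1) by Theorem \ref{thm_main}. Assume (1), let $\Phi_k\colon G\to\T_k$, $1\le k\le m$, be the coordinates of the embedding, and fix $U$.

For $u\in\C U$, let $F(u)=\{x\in G: d(\pi_Ux,u)\le E+1\}$. Fix a large constant $c$. In this proof, $O(1)$ depends only on the hierarchical structure and the maps $\Phi_k$. Let $Y_k$ be the graph with vertex set $\C U$ in which distinct $u,v$ are adjacent if $d(\Phi_kx,\Phi_ky)\le c$ for some $x\in F(u)$ and $y\in F(v)$. The group $\stab_G(U)$ acts on $Y_k$, and distinct points at distance at most $1$ are adjacent.

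\smallskip
\emph{Step 1: Lemma \ref{lem_crit} applies to $Y_k$.} The image under $\Phi_k$ of a hierarchy path from $x$ to $y$ passes within $O(1)$ of the midpoint of $[\Phi_kx,\Phi_ky]$. Since $c$ is large, it follows that
\begin{equation}\label{eq_half}
d(\Phi_kx,\Phi_ky)\le c+O(1)\quad\Longrightarrow\quad d_{Y_k}(\pi_Ux,\pi_Uy)\le2.
\end{equation}
Let $u_0,\dots,u_n$ be an edge path and let $p\in[u_0,u_n]$. Choose $x_i,y_i\in F(u_i)$ with $d(\Phi_ky_{i-1},\Phi_kx_i)\le c$. Choose $z\in F(p)$ and put $w=\mu(x_0,y_n,z)$.

Then $\pi_Uw$ is within $O(1)$ of $p$, and $\Phi_kw$ is within $O(1)$ of $[\Phi_kx_0,\Phi_ky_n]$. As $\T_k$ is a quasi-tree, $\Phi_kw$ is within $c+O(1)$ of some $[\Phi_kx_i,\Phi_ky_i]$. The point $w'=\mu(x_i,y_i,w)$ has $d(\pi_Uw',u_i)=O(1)$ and $d(\Phi_kw,\Phi_kw')\le c+O(1)$. By \eqref{eq_half}, $d_{Y_k}(p,u_i)\le\Delta$ for a constant $\Delta$.

\smallskip
\emph{Step 2: $\C U\to\prod_kY_k$ is a quasi-isometric embedding.} By Step 1, if $u,v,w$ occur in order on a geodesic, then $d_{Y_k}(u,w)\ge d_{Y_k}(u,v)+d_{Y_k}(v,w)-2\Delta$. Cutting geodesics into long pieces, we see that it suffices to prove the following: if $d(u,v)$ is large enough, then $d_{Y_k}(u,v)>2\Delta+1$ for some $k$.

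Suppose instead that $u,v$ are joined in every $Y_k$ by a path of length at most $2\Delta+1$. The set $Z$ of vertices of these paths has at most $m(2\Delta+2)$ elements. Let $R$ be large. If $d(u,v)$ is large enough, there is a subsegment $[u',v']\subset[u,v]$ of length $R$ that is at least $R$ away from the nearest-point projection of $Z$ to $[u,v]$. Write $Z=Z^-\sqcup Z^+$, according to the side of $[u',v']$ to which a point projects.

Take $x'\in\mathfrak g_U(F(u'))$ and $y'\in\mathfrak g_U(F(v'))$, and put $g(z)=\mu(x',y',z)$. Let $z,z'\in F(Z^-)$. We check that $d_V(g(z),g(z'))=O(1)$ for every $V$.
\begin{itemize}
\item If $V=U$, both points project close to $u'$.
\item If $V$ is not nested in $U$, then $d_V(x',y')\le3E$.
\item If $V\propnest U$, then one of $d_V(x',y')$ and $d_V(z,z')$ is at most $E$. This follows from (H3), because $[\pi_Ux',\pi_Uy']$ and $[\pi_Uz,\pi_Uz']$ are at least $R-O(1)$ apart.
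\end{itemize}
By (H4), $g(F(Z^-))$ lies within $O(1)$ of a point $g^-$. Likewise $g(F(Z^+))$ lies within $O(1)$ of a point $g^+$. We have $d_U(g^-,g^+)\ge R-O(1)$.

On the other hand, each of the $m$ paths has an edge from $Z^-$ to $Z^+$. Since $\Phi_k$ is quasi-median, $d(\Phi_kg^-,\Phi_kg^+)\le c+O(1)$ for every $k$. So $d_G(g^-,g^+)$ is bounded independently of $R$, a contradiction. \qed

\section{The optimal number of factors}\label{sec_optimal}

This section proves Theorem \ref{thm_hyp}. Let $G$ be an infinite hyperbolic group and let $n=\dim\partial G$. Let $X$ be the Cayley graph for a finite, symmetric, ordered generating set, with hyperbolicity constant $\delta$. Here $O(1)$ depends only on $X$. We use two results on dimension.
\begin{itemize}
\item We have $\asdim G=n+1$, and $\partial G$ with a visual metric has capacity dimension $n$ \cite{BL07}. The latter implies that there is $\epsilon>0$ such that, for all small $\tau$, the boundary is covered by $n+1$ families of $\epsilon\tau$-separated sets of diameter at most $\tau$.
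\item If a finite group $F$ acts isometrically on a proper metric space $Z$, then $\asdim F\backslash Z=\asdim Z$ \cite{Kas17}.
\end{itemize}
A product of $m$ quasi-trees has asymptotic dimension at most $m$, which proves the last sentence of Theorem \ref{thm_hyp}. If $n=0$, then $X$ is itself a quasi-tree, so we assume that $n\ge1$.

For a finite nonempty set $\sigma\subset G$, let $o(\sigma)$ be the set of vertices $x$ that minimize $\max_{z\in\sigma}d(x,z)$. Each point of $o(\sigma)$ is within $\diam\sigma$ of each point of $\sigma$. There are constants $\kappa\le C_0=O(1)$ with the following properties.
\begin{enumerate}
\item[(K1)] If the endpoints of a geodesic segment are within $K$ of a geodesic $\ell$, then all its points at distance at least $K+\kappa$ from both endpoints are within $\kappa$ of $\ell$.
\item[(K2)] $\diam o(\sigma)\le\kappa$ \cite[Lemma III.$\Gamma$.3.3]{BH99}.
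\item[(K3)] Let $\sigma$ lie in the $\kappa$-neighborhood of a bi-infinite geodesic $\ell$. Let $a,b\in\ell$ be at distance $L'$ from $o(\sigma)$, on opposite sides of a point of $\ell$ nearest to $o(\sigma)$. Then every point of $o(\sigma)$ is within $C_0$ of the midpoint of $[a,b]\subset\ell$, and $|d(a,b)-2L'|\le2C_0$.
\end{enumerate}
Property (K3) holds because $o(\sigma)$ is within $O(1)$ of $\ell$. Indeed, projecting a point far from $\ell$ to $\ell$ brings it closer to all points of $\sigma$.

\subsection{Coloring pairs on a sphere}

Call $o\subset G$ \emph{small} if it is nonempty and has diameter at most $\kappa$. Let $S(o,L)=\{x\in G:d(x,o)=L\}$. A \emph{$\lambda$-path} is a finite sequence in which consecutive terms are at most $\lambda$ apart.

\begin{lem}\label{lem_sphere}
For each $\lambda$ there is $B'$ such that every $S(o,L)$ with $o$ small is a union of $\stab_G(o)$-invariant sets $S_0,\dots,S_n$ in each of which all $\lambda$-paths have diameter at most $B'$.
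\end{lem}

\begin{proof}
There are finitely many orbits of small sets, so we may fix $o$ and a point $z\in o$. We first ignore invariance. Spheres of bounded radius are bounded, so we may assume that $L$ is large.

Each $x\in G$ is within $O(1)$ of a geodesic ray from $z$. Let $\xi_x$ be its endpoint. For $x,y\in S(o,L)$,
\[\min\{(\xi_x|\xi_y)_z,L\}=L-d(x,y)/2+O(1).\]
Let the visual metric be comparable to $a^{-(\cdot|\cdot)_z}$. Take the cover of $\partial G$ at the scale $\tau=a^{-L+\lambda+C'}$, for a sufficiently large $C'=O(1)$, and color $x$ by a family that covers $\xi_x$. Along a monochromatic $\lambda$-path, all the $\xi_x$ lie in one set of the cover. So the path has diameter at most $2\lambda+O(1)$.

It follows that the proper space $Z=\{(x,d(x,o)^2):x\in G\}\subset X\times\R$ has $\asdim Z\le n$, because the distances between its spheres tend to infinity. The finite group $F=\stab_G(o)$ acts isometrically on $Z$, so $\asdim F\backslash Z\le n$. Cover $F\backslash Z$ by $n+1$ families of uniformly bounded sets, with sets in one family more than $\lambda$ apart. Let $S_c$ be the preimage in $S(o,L)$ of the union of the $c$-th family. A $\lambda$-path in $S_c$ lies in a union of $|F|$ uniformly bounded sets, so it is uniformly bounded.
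\end{proof}

A pair has two ends, but $n+1$ colors still suffice if we only control paths along which one end stays put.

\begin{lem}\label{lem_pairs}
For each $C>0$ there are $B>0$ and maps $\chi_{o,L}\colon S(o,L)^2\to\{0,\dots,n\}$, for all small $o$ and all $L$, with the following properties.
\begin{enumerate}
\item $\chi_{o,L}(a,b)=\chi_{o,L}(b,a)=\chi_{go,L}(ga,gb)$ for all $g\in G$.
\item If $(a_0,b_0),\dots,(a_k,b_k)$ have the same color, and $d(a_0,a_i)\le C$ and $d(b_{i-1},b_i)\le C$ for all $i$, then $d(b_0,b_k)\le B$.
\end{enumerate}
\end{lem}

\begin{proof}
Give $\R^n$ the maximum norm. Since $\asdim\R^n=n$, there are $C_1$ and a partition $\R^n=W_0\sqcup\dots\sqcup W_n$ such that $6C$-paths in each $W_c$ have diameter at most $C_1$. Let $\lambda=10(C_1+2C)$. Choose the sets $S_c$ of Lemma \ref{lem_sphere} equivariantly in $o$. On $S(o,L)$, define
\[g_c(x)=\min\{d(x,S_c),\lambda/3\},\qquad f=(g_1-g_0,\dots,g_n-g_0).\]
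The map $f$ is $2$-Lipschitz. Let $\chi_{o,L}(a,b)$ be the index $c$ with $f(a)+f(b)\in W_c$. Then (1) holds.

In (2), the points $f(a_i)+f(b_i)$ form a $6C$-path in one $W_c$. Hence $\|f(b_i)-f(b_0)\|\le C_1+2C=\lambda/10$. Choose $e$ with $b_0\in S_e$. For a given $i$, choose $e'$ with $b_i\in S_{e'}$. Then
\[g_e(b_i)=(g_e-g_{e'})(b_i)\le(g_e-g_{e'})(b_0)+\lambda/5\le\lambda/5.\]
So every $b_i$ is within $\lambda/5$ of $S_e$. The nearest points of $S_e$ form a $\lambda$-path, and we can take $B=B'+\lambda$.
\end{proof}

\subsection{Markers and stations}

A \emph{line} is an oriented bi-infinite edge path in $X$ whose finite subpaths all have shortlex-least labels. Lines are geodesics, and a finite subpath of a line is determined by its initial and terminal vertices.

Let $P$ be a large integer, and order the words of length $4P$. The \emph{window} of a line $\omega$ at a vertex $z$ is the label of the subpath of length $4P$ centered at $z$. Call a window \emph{periodic} if it has a period at most $P$. We call $z$ a \emph{marker} of $\omega$ if its window is not periodic and is strictly smaller than every non-periodic window at another vertex of $\omega$ within $P$ of $z$. This depends only on the subpath of length $6P$ centered at $z$. Distinct markers of $\omega$ are more than $P$ apart.

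If a line has a non-periodic window, then any occurrence of its least such window is at a marker. This is because two equal windows at most $P$ apart are periodic. If all windows are periodic, then consecutive windows have the same least period, by the Fine--Wilf theorem \cite{FW65}. So \emph{the label of a line without markers has period at most $P$}.

Lines that fellow travel can have different markers, so we collect them all. For a line $\ell$ and $m\ge10P$, let $M_m(\ell)$ be the set of vertices $z$ with the following property: $z$ is a marker of some line $\omega$ whose subpath of length $2m$ centered at $z$ lies in the $\kappa$-neighborhood of $\ell$. We call $\omega$ a \emph{witness} for $z$. The sets $M_m(\ell)$ are equivariant, decrease as $m$ grows, and contain the markers of $\ell$.

\begin{lem}\label{lem_sparse}
There is $N=O(1)$ such that, for all sufficiently large $P$, every ball of radius $P/4$ contains at most $N$ points of $M_m(\ell)$.
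\end{lem}

\begin{proof}
We may assume that the center of the ball is within $P/4+\kappa$ of $\ell(0)$. A witness $\omega$ for a point of the ball passes through vertices within $O(1)$ of $\ell(-5P)$ and of $\ell(5P)$. There are $O(1)$ possibilities for this ordered pair of vertices, and hence for the subpath of $\omega$ between them. That subpath determines the markers of $\omega$ in the ball, and there is at most one such marker.
\end{proof}

We now fix the constants, in the order
\[(\kappa,C_0,N)\ \longrightarrow\ C\ \longrightarrow\ B\ \longrightarrow\ D\ \longrightarrow\ (R_j,P)\ \longrightarrow\ (m_j,Q)\ \longrightarrow\ L.\]
Let $C=8C_0+4r$, and let $B$ and $\chi$ be given by Lemma \ref{lem_pairs}. The number of vertices within $\kappa$ of a given geodesic and within $8D$ of a given point is at most linear in $D$. Choose an integer $D\ge\max\{B,10C\}$ for which this number is at most $2^{(D-r)/\delta-1}$. Set
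\[R_1=10D,\qquad R_{j+1}=1000R_j,\qquad P=10R_{N+1}.\]
We take $D$ large enough that Lemma \ref{lem_sparse} applies to this $P$.

Call a line $\ell$ \emph{exceptional} if $M_m(\ell)=\emptyset$ for some $m$. Such a line has no markers, so its label has period at most $P$. Hence there are finitely many orbits of exceptional lines, and finitely many exceptional lines through each vertex. Choose $m_*\ge10P$ with $M_{m_*}(\ell)=\emptyset$ for every exceptional $\ell$.

Exceptional lines are axes of elements of infinite order, so two of them share either both endpoints at infinity or neither. By the finiteness just noted, there is $Q$ such that two exceptional lines have the same endpoints whenever a subsegment of length $Q$ of one is within $\kappa$ of the other. Finally, set
\[m_j=m_*+(N+1-j)P\quad(1\le j\le N+1),\qquad L=m_1+10P+Q,\qquad L_j=L+10R_j.\]

\begin{defn}
A \emph{station} of \emph{rank} $j\le N$ of a line $\ell$ is a nonempty set $\sigma\subset M_{m_j}(\ell)$ of diameter at most $R_j$ that contains every point of $M_{m_{j+1}}(\ell)$ within $100R_j$ of $\sigma$.
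\end{defn}

\begin{lem}\label{lem_station}
Every line that is not exceptional has a station.
\end{lem}

\begin{proof}
Take $z\in M_{m_1}(\ell)$. For $1\le j\le N+1$, let $\sigma_j$ be the set of points of $M_{m_j}(\ell)$ within $R_j/2$ of $z$. These sets are nonempty and increasing. By Lemma \ref{lem_sparse}, they have at most $N$ elements. So $\sigma_j=\sigma_{j+1}$ for some $j\le N$, and this set is a station of rank $j$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_hyp}}

Let $\sigma$ be a station of rank $j$ of a line $\ell$, and let $o=o(\sigma)$. A \emph{station pair} is a pair $(a,b)$ of vertices of $\ell$ in $S(o,L_j)$ that lie on opposite sides of a point of $\ell$ nearest to $o$. We give it the color $\chi_{o,L_j}(a,b)$. An \emph{exceptional pair} is a pair of vertices at distance $2L$ on an exceptional line. We give it the color $0$.

Let $\A_c$ be the family of all pairs that receive the color $c$ in one of these ways. Each $\A_c$ is symmetric and $G$-invariant.

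\begin{lem}\label{lem_scat}
Each $\A_c$ is $D$-scattered.
\end{lem}

\begin{proof}
All members have length at least $10D$. Consider a shortest escaping chain in $\A_c$. For each term, fix a line, and if applicable a station and its rank, that give it the color $c$.

Let $(a,b)$ and $(a',b')$ be any two terms, on lines $\ell$ and $\ell'$. Their lengths differ by at most $20R_N+4C_0$. By Lemma \ref{lem_short}, $d(a,a')\le P$ and $d(b,b')\le8D\le P$. So (K1) gives:
\begin{equation}\label{eq_par}
\text{points of $[a,b]$ at distance at least $2P$ from $a$ and $b$ are within $\kappa$ of $\ell'$.}
\end{equation}

\emph{Case 1: all terms are exceptional.} By \eqref{eq_par} and the choice of $Q$, all the lines have the same endpoints. So the points $b_i$ lie within $\kappa$ of a single line and within $8D$ of $b_0$. This contradicts Lemma \ref{lem_short}(1) and the choice of $D$.

\smallskip
\emph{Case 2: some term $(a,b)$ is a station pair.} Let $\sigma$ be its station and $j$ its rank. By (K3), $\sigma$ is within $2R_j$ of the midpoint $w$ of $[a,b]$.

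Take a witness for a point $z\in\sigma\subset M_{m_j}(\ell)$. Since $L\ge m_1+10P$, \eqref{eq_par} shows that its subpath of length $2m_j$ centered at $z$ is within $2\kappa$ of $\ell'$. By (K1), its subpath of length $2(m_j-P)$ centered at $z$ is within $\kappa$ of $\ell'$. Hence
\begin{equation}\label{eq_transfer}
\sigma\subset M_{m_{j+1}}(\ell').
\end{equation}
Since $m_{j+1}\ge m_*$, the line $\ell'$ is not exceptional. So every term is a station pair.

Let $\sigma',j',w'$ be the station, rank and midpoint of $(a',b')$. By symmetry we may assume that $j\le j'$. The triangle inequality and Lemma \ref{lem_short}(2) and (3) give
\begin{equation}\label{eq_mid}
10(R_{j'}-R_j)-9D\le d(w,w')\le10(R_{j'}-R_j)+3D.
\end{equation}
So every point of $\sigma$ is within $100R_{j'}$ of $\sigma'$. By \eqref{eq_transfer}, $\sigma\subset M_{m_{j'+1}}(\ell')$. The definition of a station now gives $\sigma\subset\sigma'$, and so $d(w,w')\le4R_{j'}$. This is incompatible with \eqref{eq_mid} unless $j=j'$. Exchanging the two terms, we get $\sigma=\sigma'$.

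Thus all terms have the same station $\sigma$ and the same rank $j$. By (K3), their midpoints are within $C_0$ of a fixed point of $o(\sigma)$, and their lengths are within $2C_0$ of $2L_j$. They all point away from $p$, so $t\le|b_i|\le t+4C_0+r$. Lemma \ref{lem_short}(3) gives $d(a_0,a_i)\le C$, and the inequality $(b_{i-1}|b_i)_p\ge t-r$ gives $d(b_{i-1},b_i)\le C$.

By Lemma \ref{lem_pairs}, $d(b_0,b_k)\le B\le D$. Therefore $(b_0|b_k)_p\ge t-D$, a contradiction.
\end{proof}

By Lemma \ref{lem_station}, every line has two vertices that form a member of some $\A_c$. It follows that there is $\beta$ such that the same is true of every shortlex geodesic of length $\beta$. Otherwise, we could translate longer and longer counterexamples so that they are centered at the identity, and a subsequence would converge to a line with no such pair.

Cut the shortlex geodesic from $x$ to $y$ into pieces of length $\beta$. Proposition \ref{prop_qt}(2) gives
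\[\sum_{c=0}^n d_{Y(\A_c)}(x,y)\ge\frac13\Big\lfloor\frac{d(x,y)}{\beta}\Big\rfloor\qquad(x,y\in G).\]
Together with Proposition \ref{prop_qt}(1), this shows that $G\to\prod_{c=0}^nY(\A_c)$ is a quasi-median QT$_0$ embedding. \qed

\section{Applications}\label{sec_apps}

The first three subsections prove Theorem \ref{thm_apps}.

\subsection{Globally stable cylinders}

By \cite[Theorem 5.8]{PSZ25}, a hyperbolic space with an equivariant quasi-median quasi-isometric embedding in a finite product of quasi-trees admits invariant globally stable cylinders. By Theorem \ref{thm_hyp}, this applies to the Cayley graph of every infinite hyperbolic group, and the finite case is trivial. This proves Theorem \ref{thm_apps}(1).

\subsection{Relatively hyperbolic groups}

Let $G$ be finitely generated and hyperbolic relative to $P_1,\dots,P_k$. It has a relative HHG structure whose domains are a maximal domain $S$ and the cosets of the $P_i$ \cite[\S9]{BHS19}. The cosets are pairwise transverse, so the structure is colorable. The space $\C S$ is the coned-off Cayley graph, on which $G$ acts acylindrically \cite[Proposition 5.2]{Osi16}. The space of a coset of $P_i$ is a Cayley graph of $P_i$, so this domain is of type II when $P_i$ has property QT$_0$.

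Theorem \ref{thm_main} therefore gives one direction of Theorem \ref{thm_apps}(2). For the other, peripheral subgroups are finitely generated and undistorted \cite{Osi06}, so we can restrict the actions.

\subsection{Graphs of groups and Artin groups}

It is verified in \cite[\S\S7.2--7.4]{Tao26} that the groups in Theorem \ref{thm_apps}(3) are virtually colorable HHGs in which every domain is acylindrical or a quasi-tree. Residual finiteness is used there only to obtain separability. For a domain that is a quasi-tree, the identity is a quasi-median QT$_0$ embedding. So Theorem \ref{thm_main} applies.

\subsection{Sharpness of the hypotheses}

A group with property QT has a finite-index subgroup with property QT$_0$ \cite[Theorem 6.1]{But25}. We use this to show that neither hypothesis of Theorem \ref{thm_main} can be omitted. Non-colorable HHGs were constructed in \cite{Hag23}.

\begin{prop}\label{prop_sharp}
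\leavevmode
\begin{enumerate}
\item There is a colorable HHG without property QT.
\item There is an HHG without property QT in which every domain is acylindrical or of type II.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $\Gamma$ be a cocompact irreducible lattice in $\mathrm{PSL}_2(\R)\times\mathrm{PSL}_2(\R)$. The product structure on $\mathbb H^2\times\mathbb H^2$ makes $\Gamma$ a colorable HHG. If $\Gamma$ had property QT, then a finite-index subgroup would act on a quasi-tree with unbounded orbits. We may take this action to be cobounded \cite[Remark 3.2]{Man06}. But by \cite[Theorem 1.1]{BCFS}, every cobounded action of such a lattice on an unbounded hyperbolic space is equivalent to its action on one of the two planes.

(2) Let $\Lambda$ be an infinite simple group acting freely and cocompactly on a product of two trees \cite{BM00}. Let $g\in\Lambda*\Lambda$ be a product of two nontrivial elements, one from each factor. By Dehn filling \cite{Osi07}, for large $m$ the quotient $B$ of $\Lambda*\Lambda$ by the normal closure of $g^{3m}$ is hyperbolic relative to two copies of $\Lambda$, and the image $t$ of $g^m$ has order $3$. The group $B$ has no nontrivial finite quotient.

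Let $A=\Z^3\rtimes\langle t\rangle$, where $t$ permutes the coordinates cyclically, and let $G=A*_{\langle t\rangle}B$. Then $G$ is hyperbolic relative to $A$ and the two copies of $\Lambda$, each of which acts geometrically on a product of trees. So $G$ is an HHG whose unbounded non-maximal domains are trees \cite[Theorem 9.1]{BHS19}. Its maximal domain is acylindrical \cite[Theorem 14.3]{BHS17}.

If $G$ had property QT, then some finite-index normal subgroup $H$ would have property QT$_0$. The subgroup $H$ contains $B$. So it contains $t$ and the nontrivial element $v=[t,e_1]\in\Z^3$. The commuting elements $v$, $tvt^{-1}$ and $t^2vt^{-2}$ have trivial product.

Since $v$ is undistorted, it is loxodromic on one of the quasi-trees. The three conjugates then have the same pair of fixed points at infinity. The element $t$ preserves this pair and has order $3$, so it fixes both points. Hence the three conjugates have the same attracting point, and their product is loxodromic. This is a contradiction.
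\end{proof}

\begin{thebibliography}{BBFS19}

\bibitem[Bal17]{Bal17} S. Balasubramanya, \emph{Acylindrical group actions on quasi-trees}, Algebr. Geom. Topol. 17 (2017).

\bibitem[BBF15]{BBF15} M. Bestvina, K. Bromberg and K. Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. IH\'ES 122 (2015), 1--64.

\bibitem[BBF21]{BBF21} M. Bestvina, K. Bromberg and K. Fujiwara, \emph{Proper actions on finite products of quasi-trees}, Ann. H. Lebesgue 4 (2021), 685--709.

\bibitem[BBFS19]{BBFS19} M. Bestvina, K. Bromberg, K. Fujiwara and A. Sisto, \emph{Acylindrical actions on projection complexes}, Enseign. Math. 65 (2019), 1--32.

\bibitem[BCFS]{BCFS} U. Bader, P.-E. Caprace, A. Furman and A. Sisto, \emph{Hyperbolic actions of higher-rank lattices come from rank-one factors}, arXiv:2206.06431.

\bibitem[BDS07]{BDS07} S. Buyalo, A. Dranishnikov and V. Schroeder, \emph{Embedding of hyperbolic groups into products of binary trees}, Invent. Math. 169 (2007), 153--192.

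\bibitem[BH99]{BH99} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[BHS17]{BHS17} J. Behrstock, M. Hagen and A. Sisto, \emph{Hierarchically hyperbolic spaces I}, Geom. Topol. 21 (2017), 1731--1804.

\bibitem[BHS19]{BHS19} J. Behrstock, M. Hagen and A. Sisto, \emph{Hierarchically hyperbolic spaces II}, Pacific J. Math. 299 (2019), 257--338.

\bibitem[BL07]{BL07} S. Buyalo and N. Lebedeva, \emph{Dimensions of locally and asymptotically self-similar spaces}, Algebra i Analiz 19 (2007); arXiv:math/0509433.

\bibitem[BLR08]{BLR08} A. Bartels, W. L\"uck and H. Reich, \emph{Equivariant covers for hyperbolic groups}, Geom. Topol. 12 (2008).

\bibitem[BM00]{BM00} M. Burger and S. Mozes, \emph{Lattices in product of trees}, Publ. Math. IH\'ES 92 (2000), 151--194.

\bibitem[But25]{But25} J. Button, \emph{Generalised Baumslag--Solitar groups and hierarchically hyperbolic groups}, Algebr. Geom. Topol. 25 (2025), 2253--2279.

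\bibitem[Buy05]{Buy05} S. Buyalo, \emph{Capacity dimension and embedding of hyperbolic spaces into the product of trees}, Algebra i Analiz 17 (2005).

\bibitem[DHS20]{DHS20} M. Durham, M. Hagen and A. Sisto, \emph{Correction to the article Boundaries and automorphisms of hierarchically hyperbolic spaces}, Geom. Topol. 24 (2020), 1051--1073.

\bibitem[FW65]{FW65} N. Fine and H. Wilf, \emph{Uniqueness theorems for periodic functions}, Proc. Amer. Math. Soc. 16 (1965), 109--114.

\bibitem[Hag23]{Hag23} M. Hagen, \emph{Non-colorable hierarchically hyperbolic groups}, Internat. J. Algebra Comput. 33 (2023), 337--350.

\bibitem[HNY25]{HNY25} S. Han, H. T. Nguyen and W. Yang, \emph{Property (QT) for 3-manifold groups}, Algebr. Geom. Topol. 25 (2025), 107--159.

\bibitem[HP22]{HP22} M. Hagen and H. Petyt, \emph{Projection complexes and quasimedian maps}, Algebr. Geom. Topol. 22 (2022), 3277--3304.

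\bibitem[Kas17]{Kas17} D. Kasprowski, \emph{The asymptotic dimension of quotients by finite groups}, Proc. Amer. Math. Soc. 145 (2017); arXiv:1605.06453.

\bibitem[Kri82]{Kri82} W. Krieger, \emph{On the subsystems of topological Markov chains}, Ergodic Theory Dynam. Systems 2 (1982), 195--202.

\bibitem[Man05]{Man05} J. Manning, \emph{Geometry of pseudocharacters}, Geom. Topol. 9 (2005), 1147--1185.

\bibitem[Man06]{Man06} J. Manning, \emph{Quasi-actions on trees and property (QFA)}, J. London Math. Soc. 73 (2006), 84--108.

\bibitem[OAI26]{OAI26} OpenAI, \emph{A torsion-free hyperbolic group that is not residually finite}, preprint, September 2026, github.com/openai/math.

\bibitem[Osi06]{Osi06} D. Osin, \emph{Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems}, Mem. Amer. Math. Soc. 179 (2006).

\bibitem[Osi07]{Osi07} D. Osin, \emph{Peripheral fillings of relatively hyperbolic groups}, Invent. Math. 167 (2007), 295--326.

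\bibitem[Osi16]{Osi16} D. Osin, \emph{Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. 368 (2016), 851--888.

\bibitem[PSZ25]{PSZ25} H. Petyt, D. Spriano and A. Zalloum, \emph{Stable cylinders and fine structures for hyperbolic groups and curve graphs}, arXiv:2501.13600.

\bibitem[RS95]{RS95} E. Rips and Z. Sela, \emph{Canonical representatives and equations in hyperbolic groups}, Invent. Math. 120 (1995), 489--512.

\bibitem[Tao26]{Tao26} B. Tao, \emph{Property QT of relatively hierarchically hyperbolic groups}, Pacific J. Math. 343 (2026), 231--260; arXiv:2412.20065.

\end{thebibliography}

\end{document}
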